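\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[A second main theorem for quasiregular maps]{A second main theorem for quasiregular maps into closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
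Let $M$ be a closed $n$-manifold whose universal cover is not a rational homology sphere. We prove that a non-constant quasiregular map $\R^n \to M$ takes all values equally often: outside a set of radii of finite logarithmic measure, the counting function of every point differs from its mean $A(r)$ by at most $A(r)^{1-\delta}$. For these targets, the equidistribution theorem of Mattila and Rickman therefore has no exceptional values, and the analogue of Rickman's defect relation holds with defect sum zero for every distortion. We also show that the points of local index greater than $m$ make up a fraction $O(m^{-\delta})$ of each fiber. The main step is a power saving in the size of the proximity function.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

Let $n \geq 2$ and $K \geq 1$. A \emph{$K$-quasiregular map} between oriented Riemannian $n$-manifolds is a continuous map $f$ of class $W^{1,n}_{\mathrm{loc}}$ with $\norm{Df}^n \leq K J_f$ almost everywhere. Throughout, the target $M$ is \emph{closed}, by which we mean compact, connected, oriented and with empty boundary. We write $\abs{M}$ for its volume and $\B$ for the open unit ball of $\R^n$.

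A non-constant quasiregular map has discrete fibers and a positive local index $i(x,f)$ at every point. For a map $f$ from $\R^n$ or $\B$ to $M$, the \emph{counting function} of a point $y \in M$ and its mean over $y$ are
\[
	n_f(r,y) = \sum_{x \in f^{-1}(y),\ \abs{x}<r} i(x,f)
	\qquad\text{and}\qquad
	A_f(r) = \frac{1}{\abs{M}} \int_{r\B} J_f .
\]
The basic problem of value distribution theory is to determine how far $n_f(r,y)$ can deviate from $A_f(r)$ at an individual point $y$. We show that, under a topological condition on $M$, the deviation is of lower order at every point.

\begin{thm}\label{thm:main}
	Let $M$ be a closed Riemannian $n$-manifold, $n \geq 2$, whose universal cover is not a rational homology $n$-sphere, and let $K \geq 1$. There exists $\delta = \delta(M,K) > 0$ with the following property. For every non-constant $K$-quasiregular map $f \colon \R^n \to M$ we have $A_f(r) \to \infty$, and there is a set $E \subset [1,\infty)$ with $\int_E dr/r < \infty$ such that
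	\[
		\sup_{y \in M}\, \abs{n_f(r,y) - A_f(r)} \leq A_f(r)^{1-\delta}
		\qquad \text{for all } r \in [1,\infty) \setminus E.
	\]
\end{thm}

The hypothesis holds if $\pi_1(M)$ is infinite, or if $H^k(M;\R) \neq 0$ for some $0<k<n$. Thus the theorem covers simply connected targets such as $\S^2 \times \S^2$ and $\mathbb{CP}^2$. The conclusion fails whenever $M$ receives a non-constant quasiregular map from $\S^n$; see Remark \ref{rem:sharp}. In dimensions $2$ and $3$ the hypothesis is therefore also necessary. For $n \geq 4$ we do not decide the case of those manifolds, if there are any, which are covered by a rational homology sphere but receive no such map. We also do not determine the best exponent $\delta$.

For $n=2$, statements of this kind belong to Ahlfors' theory of covering surfaces \cite{Ahlfors}, where the Euler characteristic of the target bounds the total defect. In higher dimensions, Mattila and Rickman \cite{MR} proved that if $A_f$ is unbounded, then the average of $n_f(r,\cdot)$ against a sufficiently diffuse probability measure is asymptotic to $A_f(r)$ outside an exceptional set of radii. See Pankka \cite{Pankka} and Heikkil\"a \cite{Heikkila} for extensions. Point masses are excluded from these results, and for $M=\S^n$ they have to be.

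For the sphere, individual values are governed by Rickman's defect relation \cite{RickmanDefect}. It gives a set $E$ of finite logarithmic measure such that
\begin{equation}\label{eq:defect}
	\limsup_{r \to \infty,\ r \notin E}\ \sum_{j=1}^{l} \left(1 - \frac{n_f(r,y_j)}{A_f(r)}\right)_{+} \leq C(n,K)
\end{equation}
for all distinct points $y_1, \ldots, y_l$. When $n \geq 3$, the constant must tend to infinity with $K$, by the constructions of Rickman and of Drasin and Pankka; see \cite{DP}. For a general closed target, Holopainen and Rickman \cite{HR} bounded the number of omitted values in terms of $n$ and $K$. To our knowledge, it has remained open whether targets with non-trivial cohomology admit deficient values when $n \geq 3$ and $K$ is large. Theorem \ref{thm:main} shows that they do not: the left side of \eqref{eq:defect} is zero for every $K$. Since the estimate is uniform in $y$, the theorem of Mattila and Rickman also extends, for these targets, to all probability measures.

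\subsection{Ramification and a local estimate}

The classical second main theorem also controls multiple points. Let $n_f^{>m}(r,y)$ be the part of the sum $n_f(r,y)$ which comes from points with $i(x,f)>m$.

\begin{thm}\label{thm:ramification}
	In Theorem \ref{thm:main}, the exponent $\delta$ and the set $E$ can be chosen so that, with a constant $C = C(M,K)$,
	\[
		n_f^{>m}(r,y) \leq C m^{-\delta} A_f(r)
	\]
	for all $m \geq 1$, $y \in M$ and $r \in [1,\infty)\setminus E$.
\end{thm}

In particular, for large $r \notin E$, every point has at least $c(M,K) A_f(r)$ distinct preimages in $r\B$. Totally ramified values can still occur. For instance, a piecewise linear branched double cover $\T^2 \to \S^2$ induces a quasiregular map $\R^3 \to \S^2 \times \S^1$ which has fibers consisting of double points.

Both theorems follow from an estimate on the unit ball.

\begin{thm}\label{thm:local}
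	Let $M$ be a closed Riemannian $n$-manifold, $n \geq 2$, which is not a rational homology sphere, and let $K \geq 1$. There exist $\varepsilon = \varepsilon(M)>0$ and constants $0<\gamma<1$ and $b, C > 0$, depending only on $M$ and $K$, for which the following holds. Let $f \colon \B \to M$ be $K$-quasiregular, with $A = A_f(1) < \infty$ and $\diam f(\frac12\B) \geq \varepsilon$. Let $y \in M$ and $0<h\leq 1/2$. Then every Lipschitz function $\varphi$ vanishing outside $(1-h)\B$ satisfies
	\begin{equation}\label{eq:local_count}
		\biggl\lvert \sum_{x \in f^{-1}(y)} i(x,f)\varphi(x) - \frac{1}{\abs{M}}\int_\B \varphi J_f \biggr\rvert
		\leq C h^{-b} \Lip(\varphi) (1+A)^{1-\gamma}.
	\end{equation}
	Moreover, for every $m \geq 1$,
	\begin{equation}\label{eq:local_ram}
		n_f^{>m}(1-h,y) \leq C m^{-\gamma} A + C h^{-b}(1+A)^{1-\gamma}.
	\end{equation}
\end{thm}

Some lower bound on the diameter is needed, because a map with a tiny image can have small $A$ and a point of arbitrarily high index. For maps between closed manifolds no such condition is required.

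\begin{cor}\label{cor:closed}
	Let $M$ be as in Theorem \ref{thm:local}, let $N$ be a closed Riemannian $n$-manifold, and let $K \geq 1$. There exist $C, \delta > 0$, depending only on $M$, $N$ and $K$, such that every $K$-quasiregular map $f \colon N \to M$ of degree $d \geq 1$ satisfies
	\[
		\biggl\lvert \sum_{x \in f^{-1}(y)} i(x,f)\varphi(x) - \frac{1}{\abs{M}}\int_N \varphi J_f \biggr\rvert
		\leq C \bigl(\norm{\varphi}_\infty + \Lip(\varphi)\bigr) d^{1-\delta}
	\]
	for all $y \in M$ and all Lipschitz functions $\varphi$ on $N$. Moreover, $i(x,f) \leq C d^{1-\delta}$ for all $x \in N$.
\end{cor}

By contrast, the iterates of Mayer's power maps of $\S^n$ \cite{Mayer} have bounded distortion and points whose local index equals the degree.

\subsection{Sketch of the proof of Theorem \ref{thm:main}}

Fix $y \in M$ and put $\mu = \abs{M}^{-1} J_f\,dx$. We work with a \emph{proximity function} $v \geq 0$, which equals $\log (1/d_M(f,y))$ up to a bounded term. Functions of this kind underlie the potential-theoretic proofs of Rickman's Picard theorem by Eremenko and Lewis \cite{EL} and by Bonk and Poggi-Corradini \cite{BPC}. The function $v$ solves an equation of $n$-Laplace type, with sources at the preimages of $y$ and sinks in the set $Z = \{v \leq 1\}$. The sinks are distributed essentially like $\mu$. The error in \eqref{eq:local_count} is the flux of $v$, whose natural size is $A$, and we need to gain a power of $A$.

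The topology of $M$ enters through the reverse H\"older inequality for $J_f$ of Prywes \cite{Prywes}. It says that, at every scale, $\mu$ gives little mass to sets of small volume. On the other hand, the flux from the region where $v$ is large into $Z$ has to cross every layer $\{\dist(\cdot, Z) \approx w\}$ with $w$ small, and one of these layers has small volume. Similar reasoning is familiar from the singularity of harmonic measure with respect to volume; compare Bourgain \cite{Bourgain}.

We use this to bound $v$ on a ball by its size on a family of smaller balls which together carry only a small fraction of $\mu$. A contraction argument over all scales then gives the power saving.

\medskip
Section \ref{sect:prelim} collects standard facts on quasiregular maps and Sobolev functions. Section \ref{sect:jacobian} contains the consequences of the cohomological assumption. We introduce the proximity function in Section \ref{sect:proximity} and prove the power saving in Section \ref{sect:saving}. The results stated above are deduced in Section \ref{sect:proofs}.

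\section{Preliminaries}\label{sect:prelim}

Balls are open. If $B = B(x,r)$, then $\lambda B = B(x,\lambda r)$, and $\fint_B$ is the Lebesgue average over $B$. Unless stated otherwise, $C$ and $c$ are positive constants which depend only on $M$ and $K$ and may change from line to line.

\subsection{Quasiregular maps}

Let $\Omega \subset \R^n$ be a domain and let $f \colon \Omega \to M$ be quasiregular and non-constant. We use the following standard facts; see \cite{RickmanBook}, \cite[Chapter 14]{HKM} and, for the passage to manifolds, \cite{Notes}.

The map $f$ is discrete and open, and $J_f>0$ almost everywhere. If $\alpha$ is a smooth $k$-form on $M$ with $1 \leq k \leq n-1$, then $f^*\alpha \in L^{n/k}_{\mathrm{loc}}$ and $d f^*\alpha = f^* d\alpha$ weakly. If $\varphi \in C_c(\Omega)$, then the function
\[
	f_*\varphi(z) = \sum_{x \in f^{-1}(z)} i(x,f) \varphi(x)
\]
is continuous on $M$, and
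\begin{equation}\label{eq:change}
	\int_\Omega \varphi\, f^*\sigma = \int_M (f_*\varphi)\, \sigma
\end{equation}
for every integrable $n$-form $\sigma$ on $M$. Finally, bounded quasiregular maps $\R^n \to \R^n$ are constant.

\subsection{Exponential integrability}

For $0<\kappa \leq 1$, we write $H(\kappa)$ for any quantity of the form
\[
	H(\kappa) = \exp\Bigl( C \bigl(1+\log(1/\kappa)\bigr)^{\frac{n-1}{n}} \Bigr).
\]
What matters is that $\kappa^t H(\kappa) \to 0$ as $\kappa \to 0$, for every $t>0$.

\begin{lemma}\label{lem:trudinger}
	Let $B' \subset B$ be balls whose radii have ratio $\kappa$. Let $U \in W^{1,n}(B)$ satisfy $\norm{\nabla U}_{L^n(B)} \leq L$ and $\fint_{B'} U \leq 1$. Then, for $p \geq 1$,
	\[
		\fint_B e^{pU} \leq H(\kappa),
	\]
	where the constant in $H$ depends only on $n$, $p$ and $L$.
\end{lemma}
\begin{proof}
	Let $U_B$ and $U_{B'}$ be the averages of $U$. By Trudinger's inequality \cite[Lemmas 7.13 and 7.16]{GT}, there are constants $c_n, C_n$ for which the increasing convex function $\Phi(t) = \exp((t/(c_nL))^{n/(n-1)})$ satisfies $\fint_B \Phi(\abs{U-U_B}) \leq C_n$. Jensen's inequality on $B'$ gives $\Phi(\abs{U_{B'}-U_B}) \leq C_n\kappa^{-n}$, and hence
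	\[
		U_B \leq 1 + c_nL \bigl(\log (C_n \kappa^{-n})\bigr)^{\frac{n-1}{n}}.
	\]
	Since $e^{pt} \leq C(n,p,L)\Phi(t)$ for $t \geq 0$, we also have $\fint_B e^{p(U-U_B)} \leq C(n,p,L)$. The two estimates prove the claim.
\end{proof}

\section{Cohomology and the Jacobian}\label{sect:jacobian}

In Sections \ref{sect:jacobian}--\ref{sect:saving}, the closed manifold $M$ is not a rational homology sphere, and $f \colon \Omega \to M$ is a non-constant $K$-quasiregular map on a domain $\Omega \subset \R^n$. We put $\omega = \abs{M}^{-1}\vol_M$, regard $\mu = f^*\omega$ as a measure, and assume that $\mu(\Omega)<\infty$.

The next result is due to Prywes \cite[Section 2]{Prywes}; see also Heikkil\"a \cite{Heikkila}. It is stated there for $\Omega = \R^n$, so we include the short proof. The representation \eqref{eq:cartan} is the one used by Haj\l asz, Iwaniec, Mal\'y and Onninen \cite{HIMO}.

\begin{prop}\label{prop:RH}
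	There exists $q = q(M,K)>1$ such that
	\[
		\Bigl(\fint_B J_f^q\Bigr)^{1/q} \leq C \fint_{2B} J_f
	\]
	for every ball $B$ with $2B \subset \Omega$.
\end{prop}
\begin{proof}
	By Poincar\'e duality, there are closed forms $\alpha_0, \beta_0$ of positive complementary degrees with $\int_M \alpha_0 \wedge \beta_0 = 1$. Thus $\omega - \alpha_0\wedge\beta_0$ is exact. Embed $M$ in a Euclidean space and write a primitive as $\sum_I u_I\, dx^I$, where the $u_I$ are smooth functions on $M$ and $\abs{I} = n-1$. Differentiating, we obtain a finite sum
	\begin{equation}\label{eq:cartan}
		\omega = \sum_i \alpha_i \wedge \beta_i
	\end{equation}
	in which all factors are smooth, closed and of positive degree.

	Let $B$ have radius $r$. Choose a smooth cutoff $\varphi \geq 0$, compactly supported in $2B$, with $\varphi = 1$ on $B$ and $\abs{\nabla\varphi} \leq 2/r$. Consider a term $\alpha\wedge\beta$ of \eqref{eq:cartan} with $\deg \alpha = k$. Put
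	\[
		s = \frac{n}{n+1}, \qquad t = \frac{sn}{k}, \qquad t^* = \frac{nt}{n-t}.
	\]
	Then $1<t<n$, and the exponent conjugate to $t^*$ is $sn/(n-k)$. The homotopy operator of Iwaniec and Lutoborski \cite[Section 4]{IL} provides a form $\xi \in W^{1,n/k}(2B)$ with $d\xi = f^*\alpha$ and $\norm{\xi}_{t^*} \leq C\norm{f^*\alpha}_t$, the norms being taken over $2B$. Since $f^*\beta$ is weakly closed,
	\[
		\Bigl\lvert\int \varphi\, f^*\alpha\wedge f^*\beta\Bigr\rvert
		= \Bigl\lvert\int d\varphi\wedge\xi\wedge f^*\beta\Bigr\rvert
		\leq \frac{C}{r}\norm{f^*\alpha}_t \norm{f^*\beta}_{\frac{sn}{n-k}}
		\leq \frac{C}{r}\Bigl(\int_{2B} J_f^s\Bigr)^{1/s}.
	\]
	We sum over the terms and use $n/s = n+1$ to get $\fint_B J_f \leq C(\fint_{2B} J_f^s)^{1/s}$. The local form of Gehring's lemma \cite[Chapter V]{Giaquinta} completes the proof.
\end{proof}

We put $\theta = 1-1/q$, and use Proposition \ref{prop:RH} mostly in the following form.

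\begin{lemma}\label{lem:packing}
	Let $2B \subset \Omega$ and $\lambda \geq 1$, and let $B_j$ be pairwise disjoint balls with $\lambda B_j \subset B$. Then
	\[
		\sum_j \mu(\lambda B_j) \leq C\lambda^n \Bigl(\frac{\sum_j\abs{B_j}}{\abs{B}}\Bigr)^{\theta}\mu(2B).
	\]
	In particular, $\mu(B') \leq C(\abs{B'}/\abs{B})^\theta\mu(2B)$ for every ball $B' \subset B$.
\end{lemma}
\begin{proof}
	Let $\mathcal{M}$ be the uncentered maximal function of $J_f 1_B$. On $B_j$ it is at least $\fint_{\lambda B_j} J_f$. Hence
	\[
		\sum_j\mu(\lambda B_j) \leq C\lambda^n\int_{\bigcup_j B_j}\mathcal{M}
		\leq C\lambda^n\Bigl(\sum_j\abs{B_j}\Bigr)^\theta\norm{\mathcal{M}}_q .
	\]
	By the maximal theorem and Proposition \ref{prop:RH}, $\norm{\mathcal{M}}_q \leq C\abs{B}^{-\theta}\mu(2B)$.
\end{proof}

\section{The proximity function}\label{sect:proximity}

\subsection{Definition and equation}

Fix $\varepsilon = \varepsilon(M)>0$, smaller than the injectivity radius, such that normal coordinates on every ball of radius $\varepsilon$ distort lengths by a factor of at most $2$. This is the constant of Theorem \ref{thm:local}. Fix also a smooth non-increasing function $\zeta \colon [0,\infty) \to [0,1]$ which equals $1$ on $[0,\varepsilon/4]$ and $0$ on $[\varepsilon/2,\infty)$.

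Let $y \in M$. All constants below are independent of $y$. Define
\[
	G(z) = \int_{d_M(z,y)}^\infty \frac{\zeta(t)}{t}\,dt, \qquad z \in M.
\]
In positively oriented normal coordinates centered at $y$, put
\[
	\tau = \frac{\zeta(\abs{z})^{n-1}}{\abs{\S^{n-1}}\,\abs{z}^{n}}
	\sum_{i=1}^n(-1)^{i-1}z_i\,dz_1\wedge\cdots\wedge\widehat{dz_i}\wedge\cdots\wedge dz_n,
\]
and extend $\tau$ by zero. Then $G$ and $\tau$ are smooth on $M\setminus\{y\}$, and
\begin{equation}\label{eq:model}
	\abs{\tau} \leq C\abs{dG}^{n-1}, \qquad -dG\wedge\tau \geq c\abs{dG}^n\vol_M .
\end{equation}
The form $\sigma = -d\tau$ extends smoothly over $y$. It satisfies $0 \leq \sigma \leq C\omega$ and $\int_M\sigma = 1$, and it vanishes wherever $G>\log 2$.

The \emph{proximity function} is the continuous function $v = G\circ f\colon\Omega\to[0,\infty]$. We also set
\[
	Z = \{x\in\Omega : v(x)\leq1\}, \qquad g\,dx = f^*\sigma, \qquad
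	\nu = \sum_{x\in f^{-1}(y)} i(x,f)\,\delta_x .
\]
Thus $Z$ is closed in $\Omega$, $0 \leq g\,dx\leq C\mu$, and $g = 0$ outside $Z$.

Define a vector field $X$ almost everywhere by requiring that $(X\cdot\nabla\varphi)\,dx = -d\varphi\wedge f^*\tau$ for all functions $\varphi$. With $e = (\abs{dG}\circ f)\norm{Df}$, we have $\abs{\nabla v}\leq e$, while \eqref{eq:model} and quasiregularity give $\abs{X}\leq Ce^{n-1}$ and $X\cdot\nabla v\geq ce^n$. The last two inequalities imply $e\leq C\abs{\nabla v}$. Therefore
\begin{equation}\label{eq:structure}
	\abs{X}\leq C\abs{\nabla v}^{n-1}, \qquad X\cdot\nabla v\geq c\abs{\nabla v}^n .
\end{equation}

\begin{lemma}\label{lem:equation}
	We have $\log(1+v/k)\in W^{1,n}_{\mathrm{loc}}(\Omega)$ for all $k>0$, $v\in L^p_{\mathrm{loc}}(\Omega)$ for all $p<\infty$, and $\abs{\nabla v}^{n-1} \in L^1_{\mathrm{loc}}(\Omega)$. The identity
	\begin{equation}\label{eq:equation}
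		\int X\cdot\nabla\varphi = \int\varphi\,d\nu-\int\varphi g
	\end{equation}
	holds for all Lipschitz functions $\varphi$ with compact support in $\Omega$. It also holds for all continuous $\varphi\in W^{1,n}$ with compact support in $\Omega\setminus f^{-1}(y)$.
\end{lemma}
\begin{proof}
	Since $n \geq 2$, the function $\abs{dG}^n(k+G)^{-n}$ is integrable on $M$. By \eqref{eq:change}, $\abs{\nabla v}/(k+v)\in L^n_{\mathrm{loc}}(\Omega)$. The truncations of $\log(1+v/k)$ are Lipschitz functions of $f$, so they belong to $W^{1,n}_{\mathrm{loc}}(\Omega)$. As $v$ is finite almost everywhere, the Poincar\'e inequality gives the first assertion. The second follows from Trudinger's inequality, and the third from the first two and H\"older's inequality.

	Let $\chi$ be smooth and non-increasing, with $\chi = 1$ on $(-\infty,0]$ and $\chi = 0$ on $[1,\infty]$. For $t\geq1$, the form $\tau_t = \chi(G-t)\tau$ is smooth on $M$, and $d\tau_t = \sigma_t-\sigma$ with $\sigma_t = \chi'(G-t)\,dG\wedge\tau\geq0$. By Stokes' theorem $\int_M\sigma_t = 1$, and the support of $\sigma_t$ shrinks to $y$ as $t\to\infty$. For Lipschitz $\varphi$ with compact support,
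	\[
		\int\chi(v-t)\,X\cdot\nabla\varphi = -\int d\varphi\wedge f^*\tau_t
		= \int_M(f_*\varphi)\,\sigma_t-\int\varphi g .
	\]
	Letting $t\to\infty$ and using the continuity of $f_*\varphi$, we obtain \eqref{eq:equation}. The last assertion follows by mollification, because $X\in L^{n/(n-1)}_{\mathrm{loc}}$ away from $f^{-1}(y)$.
\end{proof}

\subsection{Logarithmic estimates}

The following lemma is the usual logarithmic Caccioppoli inequality with a second cutoff $\psi$. The gradient of $\psi$ appears only to the first power, against the flux $\abs{\nabla v}^{n-1}$.

\begin{lemma}\label{lem:cacc}
	Let $\varphi,\psi\colon\Omega\to[0,1]$ be Lipschitz, with $\varphi$ compactly supported. Let $k>0$ and $\ell = \log(1+v/k)$. Then
	\[
		\int\varphi^n\psi\abs{\nabla\ell}^n
		\leq C\int\abs{\nabla\varphi}^n
		+\frac{C}{k^{n-1}}\int\varphi^n\bigl(\psi g+\abs{\nabla\psi}\abs{\nabla v}^{n-1}\bigr).
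	\]
\end{lemma}
\begin{proof}
	For $t>0$, let $W = ((k+v)^{1-n}-(k+t)^{1-n})_+$. This function vanishes near $f^{-1}(y)$, and $0\leq W\leq(k+v)^{1-n}\leq k^{1-n}$. Testing \eqref{eq:equation} with $\varphi^n\psi W$ gives
	\[
		(n-1)\int_{\{v<t\}}\varphi^n\psi\,\frac{X\cdot\nabla v}{(k+v)^n}
		= \int W\bigl(\varphi^n\psi g+\varphi^nX\cdot\nabla\psi+n\varphi^{n-1}\psi\,X\cdot\nabla\varphi\bigr).
	\]
	By \eqref{eq:structure}, the left side is at least $c\int_{\{v<t\}}\varphi^n\psi\abs{\nabla\ell}^n$. The last term on the right contributes at most $C\int_{\{v<t\}}\psi(\varphi\abs{\nabla\ell})^{n-1}\abs{\nabla\varphi}$. We absorb it by Young's inequality, use $W \leq k^{1-n}$ in the other two terms, and let $t\to\infty$.
\end{proof}

From now on $p = n(n-1)$. For a ball $B$ with closure in $\Omega$, we measure the size of $v$ by
\[
	F(B) = \Bigl(\fint_B v^{p}\Bigr)^{1/n}, \qquad F(x,r) = F(B(x,r)).
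\]
By H\"older's inequality, $(\fint_Bv)^{n-1}\leq\fint_Bv^{n-1}\leq F(B)$. If $B'\subset B$ and the radii have ratio $\kappa$, then $F(B')\leq\kappa^{-1}F(B)$.

\begin{lemma}\label{lem:harnack}
	Let $B$ be a ball of radius $r$ with $2B\subset\Omega$, and let $B'\subset B$ be a ball of radius $\kappa r$. Then
	\begin{align}
		F(B)&\leq H(\kappa)\Bigl(F(B')+\int_{2B}g\Bigr), \label{eq:harnack}\\
		\frac1r\int_B\abs{\nabla v}^{n-1}&\leq C\Bigl(F(B)+\int_{2B}g\Bigr). \label{eq:gradient}
	\end{align}
	If in addition $2B\cap Z = \emptyset$, then
	\begin{equation}\label{eq:poles}
		\nu(\tfrac12B)\leq CF(B).
	\end{equation}
\end{lemma}
\begin{proof}
	Let $k>0$ satisfy $k^{n-1}\geq F(B')+\int_{2B}g$, and put $\ell = \log(1+v/k)$. Lemma \ref{lem:cacc}, with $\psi = 1$ and a standard cutoff $\varphi$ for $B$ in $2B$, gives $\norm{\nabla\ell}_{L^n(B)}\leq C$. Moreover $\fint_{B'}\ell\leq k^{-1}\fint_{B'}v\leq1$. By Lemma \ref{lem:trudinger}, $\fint_B(1+v/k)^p\leq H(\kappa)$. This proves \eqref{eq:harnack}.

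	Now take $B' = B$. Then
	\[
		\int_B\abs{\nabla v}^{n-1} = \int_B\abs{\nabla\ell}^{n-1}(k+v)^{n-1}
		\leq C\Bigl(\int_B(k+v)^p\Bigr)^{1/n}\leq Crk^{n-1},
	\]
	which proves \eqref{eq:gradient}. If $2B \cap Z = \emptyset$, then $g=0$ on $2B$. We obtain \eqref{eq:poles} by testing \eqref{eq:equation} with a cutoff for $\frac12B$ in $B$ and applying \eqref{eq:structure} and \eqref{eq:gradient}.
\end{proof}

\section{Power saving for the proximity function}\label{sect:saving}

We call a ball $B$ \emph{admissible} if its center lies in $Z$ and $8B\subset\Omega$. The main estimate of the paper is the following.

\begin{prop}\label{prop:saving}
	There exists $\gamma_0 = \gamma_0(M,K)\in(0,1/2]$ such that
	\[
		F(B)\leq C\bigl(1+\mu(8B)\bigr)^{1-\gamma_0}
	\]
	for every admissible ball $B$.
\end{prop}

\subsection{Balls of bounded mass}

\begin{lemma}\label{lem:base}
	For every $a_0>0$ there is a constant $C_0 = C_0(M,K,a_0)$ such that $F(B)\leq C_0$ for all admissible balls $B$ with $\mu(8B)\leq a_0$.
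\end{lemma}
\begin{proof}
	Let $u = d_M(f,y)$, so that $\abs{\nabla u}^n\leq KJ_f$, and let $0<\kappa\leq1/2$. By Morrey's inequality with exponent $nq>n$ and Proposition \ref{prop:RH}, the oscillation of $u$ on $\kappa B$ is at most $C\mu(2\kappa B)^{1/n}$. By Lemma \ref{lem:packing}, this is at most $C\kappa^\theta a_0^{1/n}$.

	The conditions $v\leq1$ and $v\leq2$ are equivalent to $u\geq u_1$ and $u\geq u_2$, respectively, for constants $u_1>u_2>0$. Since the center of $B$ lies in $Z$, we can choose $\kappa = \kappa(M,K,a_0)$ so that $v\leq2$ on $\kappa B$. Then \eqref{eq:harnack} gives $F(B)\leq H(\kappa)(2^{n-1}+Ca_0)$.
\end{proof}

\subsection{Reduction to a layer}

Let $B$ be an admissible ball of radius $r$, and let $0<w\leq r/64$. Write $\Delta(x) = \dist(x,Z)$, and note that this distance is attained for $x \in 2B$. Choose a maximal $(w/4)$-separated subset $\{x_j\}$ of the layer
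\[
	L_w = \{x\in2B : w\leq \Delta(x)\leq2w\},
\]
and points $z_j\in Z$ with $\abs{z_j-x_j}\leq2w$. The balls $B_j = B(x_j,w/4)$ cover $L_w$, the balls $\frac12B_j$ are pairwise disjoint, and
\begin{equation}\label{eq:layer_balls}
	2B_j\cap Z = \emptyset, \qquad B_j\subset B(z_j,3w).
\end{equation}
Put
\[
	S_w = \sum_jF(z_j,3w), \qquad T_w = \sup_{z\in Z\cap2B}F(z,3w).
\]
The next lemma replaces the term $\int_{2B}g$ in \eqref{eq:harnack} by these quantities.

\begin{lemma}\label{lem:layer}
	For $0<\kappa\leq1$ we have
	\[
		F(B)\leq H(\kappa)\bigl(F(\kappa B)+S_w+T_w\bigr),
	\]
	where the constant in $H$ depends only on $M$ and $K$, and in particular not on $w/r$.
\end{lemma}
\begin{proof}
	Let $k>0$ satisfy $k^{n-1}\geq F(\kappa B)+S_w+T_w$. Put $\ell = \log(1+v/k)$ and
	\[
		\psi = \min\bigl(1,(\Delta/w-1)_+\bigr).
	\]
	Then $\psi g = 0$, and $\abs{\nabla\psi}\leq w^{-1}1_{L_w}$ almost everywhere in $2B$. By \eqref{eq:layer_balls} and \eqref{eq:gradient},
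	\[
		\int_{2B}\abs{\nabla\psi}\abs{\nabla v}^{n-1}
		\leq\sum_j\frac1w\int_{B_j}\abs{\nabla v}^{n-1}
		\leq C\sum_jF(B_j)\leq CS_w\leq Ck^{n-1}.
	\]
	Hence Lemma \ref{lem:cacc} gives $\int_B\psi\abs{\nabla\ell}^n\leq C$. Since $(\log(1+t))^n\leq Ct^{n-1}$ for $t\geq0$, we also have
	\[
		\int_B\ell^n\abs{\nabla\psi}^n\leq \frac{C}{k^{n-1}}\sum_j\fint_{B_j}v^{n-1}
		\leq \frac{CS_w}{k^{n-1}}\leq C.
	\]
	Therefore $U = \psi\ell$ satisfies $\norm{\nabla U}_{L^n(B)}\leq C$. Moreover $\fint_{\kappa B}U\leq k^{-1}\fint_{\kappa B}v\leq1$. Where $\Delta\geq2w$ we have $v\leq ke^U$, so Lemma \ref{lem:trudinger} yields
	\[
		\int_{B\cap\{\Delta\geq2w\}}v^p\leq H(\kappa)k^p\abs{B}.
	\]

	The remaining set $B\cap\{\Delta<2w\}$ is covered by the balls $B(z,3w)$, where $z$ runs over a maximal $w$-separated subset of $Z\cap2B$. There are at most $C(r/w)^n$ such balls. Thus
	\[
		\int_{B\cap\{\Delta<2w\}}v^p\leq CT_w^n\abs{B}\leq Ck^p\abs{B}.
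	\]
	Adding the two estimates gives $F(B)\leq H(\kappa)k^{n-1}$.
\end{proof}

\subsection{The contraction argument}

\begin{proof}[Proof of Proposition \ref{prop:saving}]
	We will choose, in this order, a number $0<\kappa\leq1/8$, a positive integer $l$, and $0<\gamma_0\leq1/2$. The constants $C$ in this proof do not depend on these choices. Let
	\[
		Q = \sup_B\frac{F(B)}{(1+\mu(8B))^{1-\gamma_0}},
	\]
	where $B$ runs over the admissible balls; we may assume that there is one. Since $\mu(\Omega)<\infty$, Lemma \ref{lem:base} shows that $Q<\infty$.

	Fix an admissible ball $B$ of radius $r$, and put $a = \mu(8B)$. Consider the widths $w = 8^{-i}\kappa r$ with $i = 1,\ldots,l$. For each of them, the balls $\frac12B_j$ lie in $3B\cap\{w/2<\Delta<4w\}$. These $l$ sets are pairwise disjoint. We may therefore fix one of the widths $w$ so that
	\[
		\sum_j\abs{\tfrac12B_j}\leq\abs{3B}/l .
	\]
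	The number of indices $j$ is at most $D = (24\cdot8^l/\kappa)^n$.

	We have $B(z_j,24w)\subset B(x_j,26w)\subset4B$, and $B(x_j,26w)$ is the dilate of $\frac12B_j$ by the factor $208$. Thus the balls $B(z_j,3w)$ are admissible, and Lemma \ref{lem:packing}, applied in $4B$, gives
	\[
		\sum_j\mu(B(z_j,24w))\leq Cl^{-\theta}a .
	\]
	By the definition of $Q$ and H\"older's inequality,
	\begin{equation}\label{eq:S}
		S_w\leq Q\sum_j\bigl(1+\mu(B(z_j,24w))\bigr)^{1-\gamma_0}
		\leq QD^{\gamma_0}\bigl(D+Cl^{-\theta}a\bigr)^{1-\gamma_0}.
	\end{equation}
	The ball $\kappa B$ and the balls $B(z,3w)$ with $z\in Z\cap2B$ are also admissible. Their eightfold dilates lie in $4B$ and have radius at most $8\kappa r$. Hence, again by Lemma \ref{lem:packing},
	\begin{equation}\label{eq:T}
		F(\kappa B)+T_w\leq2Q\bigl(1+C\kappa^{n\theta}a\bigr)^{1-\gamma_0}.
	\end{equation}

	Put $a_0 = \max(\kappa^{-n\theta},Dl^\theta)$, and suppose that $a\geq a_0$. Then $1 \leq \kappa^{n\theta}a$ and $D \leq l^{-\theta}a$. Since $1-\gamma_0\geq1/2$, Lemma \ref{lem:layer} together with \eqref{eq:S} and \eqref{eq:T} gives
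	\[
		F(B)\leq C_1H(\kappa)\bigl(\kappa^{n\theta/2}+D^{\gamma_0}l^{-\theta/2}\bigr)\,Q\,a^{1-\gamma_0},
	\]
	where $C_1 = C_1(M,K)$. We now choose $\kappa$, then $l$, and then $\gamma_0$ so that
	\[
		C_1H(\kappa)\kappa^{n\theta/2}\leq\tfrac14, \qquad
		C_1H(\kappa)l^{-\theta/2}\leq\tfrac18, \qquad
		D^{\gamma_0}\leq2 .
	\]
	These choices, and hence $a_0$, depend only on $M$ and $K$. We obtain $F(B)\leq\frac12Q(1+a)^{1-\gamma_0}$ when $a\geq a_0$. When $a<a_0$, Lemma \ref{lem:base} gives $F(B)\leq C_0$. Therefore $Q\leq\max(C_0,Q/2)$. Since $Q$ is finite, $Q\leq C_0$.
\end{proof}

We finish this section by extending the estimate to the parts of the domain which are far from $Z$.

\begin{cor}\label{cor:global}
	Suppose that $\Omega = \B$ and that $Z$ meets $\frac12\B$. There exists $b_0 = b_0(M,K)>0$ such that, for $0<h\leq1/2$,
	\[
		\Bigl(\int_{(1-h)\B}v^p\Bigr)^{1/n}\leq Ch^{-b_0}\bigl(1+\mu(\B)\bigr)^{1-\gamma_0}.
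	\]
\end{cor}
\begin{proof}
	Put $P = (1+\mu(\B))^{1-\gamma_0}$. For $x\in\B$, let $\rho(x) = (1-\abs{x})/100$ and $B_x = B(x,\rho(x))$.

	If $4B_x$ contains a point $z\in Z$, then $B(z,5\rho(x))$ is admissible and contains $B_x$. In this case Proposition \ref{prop:saving} gives $F(B_x)\leq CP$. If $4B_x\cap Z = \emptyset$ and $\abs{x'-x}\leq\rho(x)/2$, then $B_{x'}\subset2B_x$ and $\rho(x')\geq\rho(x)/2$. In this case \eqref{eq:harnack} gives $F(B_x)\leq2F(2B_x)\leq CF(B_{x'})$. Hence, in either case,
	\[
		F(B_x)\leq C\max\bigl(P,F(B_{x'})\bigr) \qquad\text{whenever }\abs{x'-x}\leq\rho(x)/2 .
	\]

	Fix $x_0\in Z\cap\frac12\B$, so that $F(B_{x_0})\leq CP$. From a point $x\in(1-h)\B$ we can move radially to the origin, and then to $x_0$, in at most $C\log(1/h)$ such steps. Hence $F(B_x)\leq Ch^{-b_0}P$. The claim follows by covering $(1-h)\B$ with balls $B_x$ of bounded overlap.
\end{proof}

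\section{Proofs of the main results}\label{sect:proofs}

\subsection{Proof of Theorem \ref{thm:local}}

We keep the notation of Sections \ref{sect:jacobian}--\ref{sect:saving}, with $\Omega = \B$ and $A = \mu(\B)$, and we take $\gamma = \gamma_0/n$. Since $\diam f(\frac12\B)\geq\varepsilon$, some point of $\frac12\B$ is mapped to distance at least $\varepsilon/4$ from $y$. At this point $v\leq\log2$, so $Z$ meets $\frac12\B$. By Corollary \ref{cor:global},
\begin{equation}\label{eq:V}
	V := \Bigl(\int_{(1-h/2)\B}v^p\Bigr)^{1/n}\leq Ch^{-b_0}(1+A)^{1-\gamma_0}.
\end{equation}
The exponent $b$ may be increased in the course of the proof.

\begin{proof}[Proof of \eqref{eq:local_count}]
	Let $s = \frac h4(1+A)^{-\gamma}$. Cover $(1-h)\B$ by balls $B_j$ of radius $s$ whose centers form a maximal $s$-separated subset of it. There are at most $Cs^{-n}$ of them, and the balls $2B_j$ lie in $(1-h/2)\B$ and have bounded overlap. H\"older's inequality gives $\sum_jF(B_j)\leq Cs^{-n}V$. By \eqref{eq:gradient} and \eqref{eq:V},
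	\begin{align*}
		\int_{(1-h)\B}\abs{\nabla v}^{n-1}
		&\leq Cs\sum_j\bigl(F(B_j)+\mu(2B_j)\bigr)\\
		&\leq C(s^{1-n}V+sA)\leq Ch^{-b}(1+A)^{1-\gamma}.
	\end{align*}
	By \eqref{eq:equation} and \eqref{eq:structure}, the right side of \eqref{eq:local_count} therefore bounds $\abs{\int\varphi\,d\nu-\int\varphi g}$.

	It remains to replace $g\,dx$ by $\mu$. The form $\sigma-\omega$ has integral zero and is bounded independently of $y$. By Hodge theory and elliptic estimates, it equals $d\beta$ for a smooth form $\beta$ with $\abs{\beta}\leq C$. Hence
	\[
		\Bigl\lvert\int\varphi g-\int\varphi\,d\mu\Bigr\rvert
		= \Bigl\lvert\int d\varphi\wedge f^*\beta\Bigr\rvert
		\leq C\Lip(\varphi)\int_\B\norm{Df}^{n-1}
		\leq C\Lip(\varphi)A^{\frac{n-1}{n}}.
	\]
	Since $\gamma\leq1/n$, this proves \eqref{eq:local_count}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:local_ram}]
	Let $s = h/40$, and let $Y$ be the finite set of points $x\in f^{-1}(y)\cap(1-h)\B$ with $i(x,f)>m$. We have to estimate $\nu(Y)$. We split $Y$ according to the size of $\Delta(x) = \dist(x,Z)>0$.

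	The points of $Y$ with $\Delta(x)\geq s$ can be covered by at most $Cs^{-n}$ balls $B(x,s/4)$ centered at such points. By \eqref{eq:poles}, each of these balls has $\nu$-measure at most $CF(x,s/2)\leq Cs^{-1}V$. By \eqref{eq:V}, their total contribution is at most $Ch^{-b}(1+A)^{1-\gamma_0}$.

	For the points with $\Delta(x)<s$, the $5r$-covering lemma gives points $x_j$ among them such that, with $\Delta_j = \Delta(x_j)$, the balls $B_j = B(x_j,\Delta_j/20)$ are pairwise disjoint and the balls $5B_j$ cover all these points. Let $z_j\in Z$ be a point nearest to $x_j$, and put $a_j = \mu(B(x_j,17\Delta_j)) = \mu(340B_j)$. The ball $B(z_j,2\Delta_j)$ is admissible. By \eqref{eq:poles} and Proposition \ref{prop:saving},
	\[
		m<\nu(5B_j)\leq CF(x_j,\Delta_j/2)\leq CF(z_j,2\Delta_j)\leq C_2(1+a_j)^{1-\gamma_0},
	\]
	where $C_2 = C_2(M,K)$. Suppose that $m\geq2C_2$. Then $1+a_j\geq m/C_2\geq2$, and consequently
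	\[
		\nu(5B_j)\leq Cm^{-\gamma_0}a_j .
	\]

	We claim that $\sum_ja_j\leq CA$. Cover $(1-h)\B$ by balls $B'$ of radius $s$ whose centers form a maximal $s$-separated subset of it. The balls $36B'$ lie in $\B$ and have bounded overlap. If $x_j\in B'$, then $340B_j\subset18B'$. Lemma \ref{lem:packing} gives $\sum_{x_j\in B'}a_j\leq C\mu(36B')$, and the claim follows by summing over $B'$. This proves \eqref{eq:local_ram} for $m\geq2C_2$.

	For $m<2C_2$, apply \eqref{eq:local_count}, with $h/2$ in place of $h$, to a cutoff which equals $1$ on $(1-h)\B$. This gives $\nu(Y)\leq A+Ch^{-b}(1+A)^{1-\gamma}$, which suffices for these $m$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:ramification}}

The exceptional set comes from a growth lemma of Borel type.

\begin{lemma}\label{lem:borel}
	Let $A\colon(0,\infty)\to(0,\infty)$ be continuous, non-decreasing and unbounded, and let $\eta>0$. Put $h = h(r) = A(r)^{-2\eta}$. Then, for all $r\geq1$ outside a set of finite logarithmic measure,
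	\[
		A(re^{h})-A(re^{-h})\leq2A(r)^{1-\eta}.
	\]
\end{lemma}
\begin{proof}
	Put $T(t) = \log A(e^t)$. For a large integer $k$, let $I_k$ be the bounded interval on which $k\leq T<k+1$, and let $h_k = e^{-2\eta k}$. Let $I_k'$ consist of the points of $I_k$ at distance more than $h_k$ from its endpoints. Since $T$ is monotone and varies by at most $1$ on $I_k$,
	\[
		\int_{I_k'}\bigl(T(t+h_k)-T(t-h_k)\bigr)\,dt\leq2h_k .
	\]
	Hence $T(t+h_k)-T(t-h_k)\leq e^{-\eta(k+1)}$ for all $t\in I_k$ outside a set of measure at most $2h_k(1+e^{\eta(k+1)})$. These measures are summable in $k$. For the remaining $t \in I_k$ and $r = e^t$, we have $h(r)\leq h_k$, and so $A(re^h)\leq A(re^{-h})\exp(A(r)^{-\eta})$. The claim follows because $e^x-1\leq2x$ on $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:ramification}]
	Suppose first that $M$ itself is not a rational homology sphere, and write $A(r) = A_f(r)$. Lemma \ref{lem:packing} gives $0<A(1)\leq Cr^{-n\theta}A(2r)$ for $r \geq 1$. Thus $A(r)\to\infty$, as was first shown by Bonk and Heinonen \cite[Theorem 1.11]{BH}. Since $f$ is non-constant, its image is not contained in the coordinate ball of radius $\varepsilon$ around $f(0)$. Hence $\diam f(\frac r2\B)\geq\varepsilon$ for all large $r$.

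	Let $\gamma$ and $b$ be as in Theorem \ref{thm:local}, and put $\eta = \gamma/(2b+3)$. Let $r$ be large and outside the exceptional set of Lemma \ref{lem:borel}, and put $h = A(r)^{-2\eta}$. Then $h \leq 1$ and $A(re^h)\leq3A(r)$. We apply Theorem \ref{thm:local} to the map $x\mapsto f(re^hx)$, with $h/4$ in place of $h$.

	Choose functions $0\leq\varphi_\pm\leq1$ with $\Lip(\varphi_\pm)\leq C/h$ as follows. The function $\varphi_+$ equals $1$ on $e^{-h}\B$ and vanishes outside $e^{-h/2}\B$. The function $\varphi_-$ equals $1$ on $e^{-2h}\B$ and vanishes outside $e^{-h}\B$. Both vanish outside $(1-h/4)\B$, and for both the error in \eqref{eq:local_count} is at most
	\[
		Ch^{-b-1}A(r)^{1-\gamma} = CA(r)^{1-\eta}.
	\]
	Therefore, for every $y\in M$,
	\[
		A(re^{-h})-CA(r)^{1-\eta}\leq n_f(r,y)\leq A(re^h)+CA(r)^{1-\eta}.
	\]
	By Lemma \ref{lem:borel},
	\begin{equation}\label{eq:final_count}
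		\abs{n_f(r,y)-A_f(r)}\leq CA_f(r)^{1-\eta}.
	\end{equation}

	In the same way, \eqref{eq:local_ram} gives $n_f^{>m}(r,y)\leq Cm^{-\gamma}A(r)+CA(r)^{1-\eta}$. For $m\leq2A(r)$ this implies
	\begin{equation}\label{eq:final_ram}
		n_f^{>m}(r,y)\leq Cm^{-\eta}A_f(r).
	\end{equation}
	For $m>2A(r)$ the left side of \eqref{eq:final_ram} vanishes, since $n_f(r,y)\leq2A(r)$ when $r$ is large.

	Now let $M$ be as in Theorem \ref{thm:main}, and suppose that it receives a non-constant quasiregular map from $\R^n$. We claim that some finite cover $M'$ of $M$ is not a rational homology sphere. If $\pi_1(M)$ is finite, we take the universal cover. In general, $\pi_1(M)$ has polynomial growth by a theorem of Varopoulos \cite[Theorem X.5.1]{VSC}, so it has a nilpotent subgroup of finite index by Gromov's theorem \cite{Gromov}. If this subgroup is infinite, then so is its abelianization, and the corresponding cover has $H^1(M';\R)\neq0$. This proves the claim.

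	Fix such a cover, of degree $D$, and give it the lifted metric. The map $f$ lifts to a $K$-quasiregular map $f'\colon\R^n\to M'$ with the same local indices, and $A_f = DA_{f'}$. The counting functions of $f$ at $y$ are the sums of those of $f'$ at the $D$ points above $y$. Hence \eqref{eq:final_count} and \eqref{eq:final_ram} for $f'$ imply the same estimates for $f$. Both theorems follow with $\delta = \eta/2$, after adding a bounded interval to the exceptional set.
\end{proof}

\begin{rem}\label{rem:sharp}
	Suppose that $\pi\colon\S^n\to M$ is quasiregular of degree $D\geq1$. Let $f_0\colon\R^n\to\S^n\setminus\{0,\infty\}$ be the Zorich map; see \cite[Chapter I]{RickmanBook}. Its fibers are the orbits of a crystallographic group acting on the first $n-1$ coordinates, and its local indices are the orders of the stabilizers. Hence $r^{1-n}n_{f_0}(r,z)$ is uniformly bounded for $r \geq 1$, and it tends to the same positive limit for all $z\neq0,\infty$. For $f = \pi\circ f_0$, dominated convergence gives
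	\[
		\lim_{r\to\infty}\frac{n_f(r,\pi(\infty))}{A_f(r)}\leq\frac{D-1}{D}.
	\]
	Thus the conclusion of Theorem \ref{thm:main} fails for $M$. In dimensions $2$ and $3$ every simply connected closed manifold is diffeomorphic to the sphere, so this applies to all manifolds excluded from the theorem.
\end{rem}

\subsection{Proof of Corollary \ref{cor:closed}}

\begin{proof}
	Any three points of $N$ lie in $\Psi(\frac12\B)$ for some orientation-preserving smooth embedding $\Psi\colon\overline{\B}\to N$. By the compactness of $N^3$, finitely many embeddings $\Psi_i$ suffice for all triples. Put $U_i = \Psi_i(\frac12\B)$. For each of the finitely many subfamilies of $\{U_i\}$ which cover $N$, fix a subordinate smooth partition of unity.

	Since $d \geq 1$, the map $f$ is onto, so there are $x_1,x_2\in N$ with $d_M(f(x_1),f(x_2))\geq\varepsilon$. The sets $U_i$ which contain both points cover $N$. For each of them, Theorem \ref{thm:local} applies to $f\circ\Psi_i$, with $h = 1/2$, with $A\leq d$, and with a distortion depending only on $K$ and $N$. The first assertion follows from \eqref{eq:local_count} by splitting $\varphi$ with the partition of unity.

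	For the second assertion, let $x \in N$ have index $I = i(x,f)\geq2$. We apply \eqref{eq:local_ram} with $m = I-1$ in one of these charts containing $x$, and obtain $I\leq CI^{-\gamma}d+Cd^{1-\gamma}$. Hence $I\leq Cd^{1/(1+\gamma)}$, and both assertions hold with $\delta = \gamma/(1+\gamma)$.
\end{proof}

\end{document}
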